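\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.7cm,right=2.7cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Exact cloaking for Maxwell's equations]{Exact cloaking for time harmonic Maxwell equations via non-singular media}
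\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that perfect electromagnetic cloaking does not require singular materials. For any given frequency, we construct a permittivity and a permeability in a spherical shell which are real, symmetric, bounded, and uniformly elliptic, and for which the scattered field vanishes identically, whatever the incident wave and whatever is placed inside the shell. The main step is to show that every weak, nonlocal, lossless, and reciprocal response is realized exactly by an ordinary medium. This is done by an iteration which moves the nonlocal terms to smaller and smaller cubes without increasing the contrast.
\end{abstract}

\maketitle

\noindent{\bf Key words.} cloaking, transformation optics, Maxwell's equations, uniform ellipticity.

\medskip
\noindent{\bf AMS subject classification.} 35Q61, 35R30, 78A45, 78A46.

\section{Introduction and statements of results}

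Pendry, Schurig, and Smith \cite{PSS} showed how to hide a region from electromagnetic waves by a change of variables that opens a point into a ball. Leonhardt \cite{Leo} proposed a related scheme for light rays, and Greenleaf, Lassas, and Uhlmann \cite{GLU} had used the same map for Calder\'on's problem. The resulting cloak is perfect; see \cite{GKLU1} for a rigorous analysis. It is also singular, since its permittivity and permeability degenerate at the boundary of the hidden region.

Much of the mathematical theory has been devoted to removing this singularity. Kohn, Shen, Vogelius, and Weinstein \cite{KSVW} replaced the point by a ball of radius $\rho$, and their scheme was analyzed for acoustic waves in, e.g., \cite{KOVW, NV}. For the Maxwell equations, it was studied at a fixed frequency by Bao, Liu, and Zou \cite{BLZ} and by Nguyen and Tran \cite{NT1}. In the time domain, Nguyen and Tran \cite{NT2} proved that the visibility is of the order $\rho^3$, which is optimal for their device. Additional coatings can reduce the scattering further \cite{AKLLY}. In all these works the cloak is approximate, and its ellipticity constant blows up as $\rho \to 0$. This leaves a basic question: can a cloak be both exact and non-singular?

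Several results point to a negative answer. Smooth isotropic media are determined by measurements at one frequency \cite{OPS, CZ}, and Lipschitz anisotropic media satisfy the unique continuation principle \cite{NW}. For the conductivity equation in the plane, cloaking requires a strong degeneracy \cite{ALP}. On the other hand, Demchenko \cite{Dem} found a compactly supported Maxwell field in a medium with H\"older coefficients. Recently, self-similar constructions have produced distinct uniformly elliptic conductivities in three dimensions with the same Dirichlet-to-Neumann map \cite{OAI, CJLT}; see also \cite{Sharp}. These examples concern either a single field or a pair of specially designed static media. A cloak must reproduce the response of the homogeneous space, for all incident waves and all objects.

In this paper we answer the question positively for the full Maxwell system at an arbitrary frequency. Let $B_r$ be the ball of radius $r$ centered at the origin of $\R^3$. We call a pair $(\eps, \mu)$ of measurable, real, symmetric matrix-valued functions {\it regular} if, for some $\Lambda \ge 1$,
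\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^2 \le \eps(x)\xi\cdot\xi, \; \mu(x)\xi\cdot\xi \le \Lambda |\xi|^2 \quad \mbox{ for a.e. $x$ and all } \xi \in \R^3.
\end{equation}
Given $\omega > 0$ and a current $\mathcal J \in [L^2(\R^3)]^3$ with compact support in $\R^3\setminus \bar B_2$, consider
\begin{equation}\label{max}
\begin{cases}
\nabla\times E_c = i\omega \mu_c H_c, \\[4pt]
\nabla\times H_c = -i\omega\eps_c E_c + \mathcal J.
\end{cases}
\end{equation}
Solutions are taken in $H_{\rm loc}(\curl)$, and they are called radiating if they satisfy the Silver--M\"uller condition. Let $(E,H)$ be the radiating field generated by $\mathcal J$ in the homogeneous space, where both coefficients equal $I$. Our main result is the following.

\begin{theorem}\label{thm}
Let $\omega>0$. There exists a regular pair $(\eps_c,\mu_c)$, equal to $(I,I)$ outside $B_2$, with the following properties for every $\mathcal J$ as above.
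\begin{enumerate}
\item[i)] System \eqref{max} has a radiating solution in $\R^3$ which vanishes in $B_1$.
\item[ii)] Every radiating solution of \eqref{max} in $\R^3\setminus \bar B_1$ satisfies
\[
(E_c,H_c) = (E,H) \quad \mbox{ in } \R^3\setminus \bar B_2.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The solution in i) remains a solution when the coefficients in $B_1$ are changed arbitrarily. Assertion ii) assumes nothing in $B_1$ or on $\partial B_1$, so it also covers obstacles and sources placed there. No lossy layer is used. To our knowledge, this is the first exact cloak for the Maxwell equations that satisfies \eqref{ell}. By i), it is not the image of the homogeneous space under a bi-Lipschitz map, although it has the same scattering data at the frequency $\omega$.
\end{remark}

\begin{remark}\rm
The cloak depends on $\omega$, and the proof gives no useful bound on $\Lambda$. Its coefficients are discontinuous; by \cite{NW}, assertion i) is impossible with Lipschitz coefficients. We do not claim that the field inside $B_2$ is unique.
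\end{remark}

Let us describe the approach. Exact cloaking is fairly easy if the material may be nonlocal, that is, if it may measure the field at one place and respond at another. This is the principle of the active cloak of Miller \cite{Mil}. The heart of the proof is Proposition~\ref{pro-step}, which replaces a weak nonlocal term in a cube, with no error, by a regular medium and weak nonlocal terms in much smaller cubes. The regular medium belongs to a fixed finite list and equals $(I,I)$ in the small cubes. The step can therefore be repeated indefinitely at the same contrast.

The step has two parts. First, the nonlocal term is approximated by a regular medium. For the static part we use networks of resistors, in the spirit of Camar-Eddine and Seppecher \cite{CS} (see also \cite{MS}), and we adjust the coupling between $E$ and $H$ by winding electric flux lines around magnetic ones. Second, the remaining error, which has infinite rank, is canceled. Small cubes along the boundary measure the field and exchange infinitely many signals through anisotropic rods. Each rod is a thin slice of the homogeneous space stretched by a change of variables, and is reminiscent of the wormholes of \cite{GKLU2}. High modes decay more slowly along the rods than they do in the error, and this allows an exact cancellation by a fixed point argument.

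Section~\ref{sc-real} contains the realization of nonlocal media by regular ones. Theorem~\ref{thm} is derived from it in Section~\ref{sc-thm}.

\section{Realization of nonlocal media}\label{sc-real}

After replacing $iH$ by $H$, the homogeneous Maxwell system takes the real form
\[
\M u = \omega A u, \quad \mbox{ where } u = (E,H), \quad \M u = (\nabla\times H, \nabla\times E), \quad A = \operatorname{diag}(\eps,\mu).
\]
In this section all spaces are real, $\la\cdot,\cdot\ra$ is the scalar product of $L^2$ or $\ell^2$, and $0<\omega\le 1$. The domain $\Omega$ is a cube of side at most $1$ or the cubical shell $\Omega_0 = \{1/4<|x|_\infty<3\}$. A {\it free field} in $\Omega$ is a solution $u \in [L^2(\Omega)]^6$ of $\M u=\omega u$. Its components solve the Helmholtz equation $\Delta w+\omega^2w=0$. Set
\[
g(x) = \frac{\cos \omega|x|}{4\pi|x|}, \qquad Gp = (\nabla\dive + \omega^2 + \omega\M)(g*p).
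\]
Then $(\M-\omega)Gp = G(\M-\omega)p = \omega p$ for compactly supported $p$. On $[L^2(\Omega)]^6$ the operator $G$ is symmetric, and $G = G^0+\omega G^1+O(\omega^2)$. Here $-G^0$ is the orthogonal projection onto pairs of gradients in $\R^3$, restricted to $\Omega$, and $G^1p = \M((4\pi|x|)^{-1}*p)$.

A {\it medium} is a bounded, symmetric, coercive operator $A = I+V$ on $[L^2(\Omega)]^6$. It is regular if it is the multiplication by a regular pair. We say that $V$ is supported in $F$ if $V = 1_FV1_F$. By the Lax--Milgram lemma, $1-G^0V$ is invertible, with a bound depending only on the ellipticity of $A$. The same holds for $1-GV$ when $\omega$ is below a threshold depending only on the ellipticity, as it always will be. For free fields $u,u'$, we define Green's operator, the total field, and the {\it response} by
\[
G_A = (1-GV)^{-1}G, \qquad u_A = (1-GV)^{-1}u, \qquad T_A(u,u') = \la Vu_A,u'\ra.
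\]
The static operator $G_A^0$ is defined in the same way from $G^0$. The resolvent identity gives
\begin{equation}\label{res}
\begin{gathered}
G_{A+X} = (1-G_AX)^{-1}G_A, \qquad u_{A+X} = (1-G_AX)^{-1}u_A, \\
T_{A+X}(u,u') = T_A(u,u') + \la X(1-G_AX)^{-1}u_A,u'_A\ra.
\end{gathered}
\end{equation}

In a small cube a regular medium couples $E$ and $H$ only weakly, and we must keep track of this. Each of our Hilbert spaces is the sum of an electric and a magnetic copy of one space. An operator $K$ between two of them has a diagonal part $K^d$ and an off-diagonal part $K^o$. For $0<\theta\le1$, set
\[
\|K\|_\theta = \|K^d\| + \theta^{-1}\|K^o\|.
\]
This norm is submultiplicative, and $\|K\|\le\|K\|_\theta\le 2\|K\|/\theta$. We take $\theta=\kappa\omega \le 1$, where $\kappa\ge1$ is a large constant. Then $\|G\|_\theta\le C$. For linear maps $L_1,L_2$ defined on free fields, we write
\[
L_1u = \cO(M)L_2u \quad \mbox{ if } L_1 = KL_2 \mbox{ for some $K$ with } \|K\|_\theta\le M.
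\]
A form $T$ is {\it $\cO(M)$ in terms of $L_2u$} if $T(u,u') = \la RL_2u,L_2u'\ra$ with $R$ symmetric and $\|R\|_\theta\le M$. For $\ell\in[L^2]^3$, we write $\la \ell,u\ra = (\la\ell,E\ra,\la\ell,H\ra)$.

The construction involves two absolute constants $\gamma$ and $a_0$, fixed in Lemmas~\ref{lem-sensor} and \ref{lem-approx}, a large integer $m$, and an integer $n$ which is large depending on $m$. The letters $C,c$ denote positive absolute constants. In particular, {\it the exponent in $n^C$ never depends on $m$}. Constants $C_n$ may depend on $m$ and $n$, but not on $\kappa$ or $\omega$. Set
\[
m_k = m+\gamma\sqrt k, \qquad \eta = n^{-a_0-5}, \qquad \rho = n^{-1/2}.
\]

\begin{definition}\label{def}
Let $P$ be an open cube of side $s$ and let $\delta_P = s^{-1}\operatorname{dist}(\cdot,\partial P)$. Divide $P$ into $n^3$ equal cubes $P'$, and let $\widehat{P'}$ be the union of those which touch $P'$. A countable family $(\ell_i)\subset[L^2(P)]^3$ is admissible in $P$ if, for each $P'$, the $\ell_i$ which do not vanish on $\widehat{P'}$ can be given distinct integers $k=k_{P'}(i)\ge1$ such that
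\[
\|\delta_P^{-m_k}\ell_i\|_{L^2(\widehat{P'})}\le1.
\]
An operator $X$ is admissible in $P$ if, for some admissible family and some symmetric $Y$,
\[
X = S^*YS, \qquad Su = \big(u1_{\{\delta_P>3/n\}},\,(\la\ell_i,u\ra)_i\big), \qquad \|Y\|_{s\theta}\le\eta.
\]
\end{definition}

This notion is invariant under the dilation which maps $P$ onto the unit cube $Q=(0,1)^3$ and $\omega$ to $s\omega$. Summing over $P'$ and $k$, we get
\begin{equation}\label{S-bound}
\|S\|\le n^2, \qquad \|S1_{\{\delta_P\le3/n\}}\|\le n^{2-m}, \qquad \|X\|_{s\theta}\le n^{-a_0-1}.
\end{equation}
We shall prove that $m$, $n$, $\kappa$, $\Lambda$, and $\omega_0>0$ can be chosen so that the following three results hold for all $0<\omega\le\omega_0$. The regular media in them satisfy \eqref{ell} with this $\Lambda$.

\begin{proposition}\label{pro-step}
Let $X$ be admissible in $Q$. There exist finitely many disjoint cubes $P\subset Q$ of total volume at most $1/2$, operators $X_P$ admissible in $P$, and a regular medium $A$ equal to $I$ in these cubes, such that $A+\sum X_P$ and $I+X$ have the same response.
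\end{proposition}

\begin{proposition}\label{pro-cube}
If $X$ is admissible in $Q$, then $I+X$ has the same response as a regular medium.
\end{proposition}

\begin{proposition}\label{pro-shell}
Let $O = B_2\setminus \bar B_{1/2}\subset\Omega_0$. There exists $t(\omega)>0$ such that, for every symmetric operator $T$ on $[L^2(O)]^6$ with $\|T\|\le t(\omega)$, some regular medium $A$ in $\Omega_0$ satisfies $T_A(u,u')=\la Tu,u'\ra$ for all free fields $u,u'$ in $\Omega_0$.
\end{proposition}

\subsection{Sensors, channels, and networks}

In this subsection $(\Omega,h)$ is either $(Q,1/n)$ or $(\Omega_0,1/100)$. We divide $\Omega$ into cubes of side $h$, called cells. The boundary cells are those which touch $\partial\Omega$. We denote by $d(x)$ the distance from $x \in \Omega$ to $\partial\Omega$ in the maximum norm, {\it divided by $h$}.

Our first aim is to measure a field by functions which vanish to high order on the walls of the cells. We use an elementary inequality of the type of Levinson's log-log theorem.

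\begin{lemma}\label{lem-lev}
Let $\delta$ be the distance to the planes $\{x_i\in\mathbb Z\}$, $i=1,2,3$. Let $0<r\le1$ and $\nu\ge1$. If $w$ solves the Helmholtz equation in the ball $B(x,r)$, then
\[
|w(x)|\le C^\nu r^{-\nu-3/2}\|\delta^\nu w\|_{L^2(B(x,r))}.
\]
\end{lemma}

\begin{proof}
We may assume that $w$ is continuous on the closed ball. Let $y$ maximize $(r-|y-x|)^{\nu+3/2}|w(y)|$ and set $s=r-|y-x|$. Then $|w|\le2^{\nu+3/2}|w(y)|$ in $B(y,s/2)$. The ball $B(y,s/100)$ contains a ball $B(z,cs)$ on which $\delta\ge cs$. The three-ball inequality with center $z$ and radii $cs$, $s/20$, $s/4$, together with the interior estimate at $y$, gives
\[
|w(y)|\le C\big(s^{-3/2}\|w\|_{L^2(B(z,cs))}\big)^{\vartheta}\big(2^{\nu+3/2}|w(y)|\big)^{1-\vartheta}
\]
for an absolute $\vartheta\in(0,1)$. Hence $r^{\nu+3/2}|w(x)|\le s^{\nu+3/2}|w(y)|\le C^\nu\|\delta^\nu w\|_{L^2(B(x,r))}$.
\end{proof}

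\begin{lemma}\label{lem-sensor}
There are absolute constants $\gamma,c_1>0$ with the following property. Let $(\ell_i)$ be admissible in $Q$ if $\Omega=Q$, and empty otherwise. There exist functions $\varphi_j$, each supported in the part $\{d\le3/10\}$ of one boundary cell, such that those of a given cell are admissible in that cell and carry distinct integers $q_j\ge1$. Moreover, with
\[
\sigma_bu = \big(e^{-b\sqrt{q_j}}\la\varphi_j,u\ra\big)_j,
\]
every medium $A$ for which $A-I$ is supported in $\{d>1/3\}$ satisfies
\begin{equation}\label{master}
u1_{\{d>1/5\}} = \cO(n^C)\sigma_{c_1}u_A, \qquad \big(\la\ell_i1_{\{d<1/5\}},u_A\ra\big)_i = \cO(n^{C-m})\sigma_{c_1}u_A.
\end{equation}
\end{lemma}

\begin{proof}
We take $h$ as the unit of length, so that $\delta=\delta_P$ in each cell $P$. Let $\mathcal H$ be the space of $\R^3$-valued $L^2$ solutions of the Helmholtz equation in $\{d<3/10\}$, and let $\Sigma=\{0.15<d<0.18\}$. The family $(\varphi_j)$ has two parts.

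\medskip\noindent{\it New sensors.} For a boundary cell $P$, let $O_P$ be the $1/100$-neighborhood of $P\cap\Sigma$. Cover $P\cap\Sigma$ by boundedly many small balls and truncate the expansions in spherical harmonics. This shows that the restriction of Helmholtz solutions from $L^2(O_P)$ to $H^1(P\cap\Sigma)$ has singular values at most $Ce^{-c\sqrt k}$. Thus there are unit vectors $e_k\in [L^2(O_P)]^3$ such that
\[
\|w\|_{H^1(P\cap\Sigma)}^2\le C\sum_k e^{-2c\sqrt k}\la e_k,w\ra^2 \quad \mbox{ for } w\in\mathcal H.
\]
By Lemma~\ref{lem-lev} with $r=1/100$ and the Hahn--Banach theorem, $\la e_k,w\ra=C^{m_{54k}}\la e_k',w\ra$ on $\mathcal H$, where $e'_k$ is supported in $\widehat P\cap\{1/10<d<3/10\}$ and $\|\delta^{-m_{54k}}e_k'\|\le1$. The new sensors are the restrictions of the $e_k'$ to single cells. Each cell receives at most $27$ sequences, so its new sensors can be given distinct odd integers $q\le54k$. If $\gamma$ and $c_1$ are small, we obtain
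\begin{equation}\label{new}
\|w\|_{H^1(\Sigma)}\le C^m\|\sigma_{c_1}w\| \le n\|\sigma_{c_1}w\| \quad \mbox{ for } w\in\mathcal H.
\end{equation}

\noindent{\it Inherited sensors.} Let $\varpi_k$ equal $\delta^{m_k}$ where $d<1/20$, $\delta^{m_{2k}}$ where $1/20\le d<3/10$, and $0$ elsewhere. For $d(x)<1/5$, apply Lemma~\ref{lem-lev} with $r=d(x)/2$, taking $\nu=m_k$ if $d(x)<1/30$ and $\nu=m_{2k}\le2m_k$ otherwise. We get
\[
d(x)^{m_k}|w(x)|\le C^{m_k}d(x)^{-3/2}\|\varpi_kw\|_{L^2(B(x,d(x)/2))}.
\]
Since $\delta_Q=hd$, Fubini's theorem yields, for each boundary cell $P'$,
\[
\|\delta_Q^{m_k}w\|_{L^2(P'\cap\{d<1/5\})}\le (Ch)^{m_k}\|\varpi_kw\|_{L^2(\widehat{P'})}.
\]
If $\ell_i\ne0$ on $P'$, we use this with the largest of the numbers $k_P(i)$, $P\subset\widehat{P'}$. The right-hand side decreases with $k$, so
\[
|\la\ell_i1_{\{d<1/5\}},w\ra|\le 27\sum_P(Ch)^{m_{k_P(i)}}\|\varpi_{k_P(i)}w\|_{L^2(P)},
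\]
where the sum is over the boundary cells for which $k_P(i)$ is defined. By the Hahn--Banach theorem, there are $\ell_{i,P}=\varpi_{k_P(i)}e_{i,P}$, with $e_{i,P}$ in the unit ball of $[L^2(P)]^3$, such that
\begin{equation}\label{old}
\la\ell_i1_{\{d<1/5\}},w\ra = 27\sum_P(Ch)^{m_{k_P(i)}}\la\ell_{i,P},w\ra \quad \mbox{ for } w\in\mathcal H.
\end{equation}
These are the inherited sensors, and we give $\ell_{i,P}$ the integer $q=2k_P(i)$.

\medskip
We check admissibility in a cell $P$. For each of its $n^3$ subcubes $P'$, the set $\widehat{P'}$ lies in $\{d<1/10\}$ or in $\{d>1/20\}$. In the first case only inherited sensors are present, and we number them by $k_P(i)$. In the second case we number all the sensors by $q$.

Both $E_A$ and $H_A$ belong to $\mathcal H$, so \eqref{old} gives the second relation in \eqref{master}. For the first, let $\chi$ be a smooth function equal to $0$ for $d\le0.15$ and to $1$ for $d\ge0.18$. Each component of $u_A-u$ is the convolution of $g$ with a distribution supported in $\{d\ge1/3\}$. Green's formula therefore gives $u=-g*([\Delta,\chi]u_A)$ in $\{d>1/5\}$. This formula acts on the electric and the magnetic field separately, and we conclude by \eqref{new}.
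\end{proof}

We next construct signals which cross a thin gap well but are almost invisible from a distance. Let $\cZ=\{(x',x_3): |x'|<1,\ |x_3|<1\}$.

\begin{lemma}\label{lem-channel}
There exist $f_k^\pm\in[L^2(\cZ)]^3$, $k\ge1$, supported in $\{\rho\le\pm x_3\le2\rho\}$, with $\sum_k\|f_k^\pm\|^2\le1$ and the following properties.
\begin{enumerate}
\item[i)] For $a,a'\in\R^2$, one has $\la G(a_1f_k^+,a_2f_k^+),(a_1'f_l^-,a_2'f_l^-)\ra=\tau_k\delta_{kl}\,a\cdot a'$, where $\tau_k\ge c\rho^6e^{-C\rho\sqrt k}$.
\item[ii)] The orthogonal projection $\tilde f_k^\pm$ of $f_k^\pm$ onto the Helmholtz solutions in $[L^2(\cZ)]^3$ satisfies $\|\tilde f_k^\pm\|\le Ce^{-4\sqrt k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $f_k^\pm=k^{-1}\psi_k(x')1_{(\rho,2\rho)}(\pm x_3)e_3$, where $\|\psi_k\|=1$ and $\psi_k$ is supported in a small fixed square centered at $0$. Since $e_3\cdot\nabla\times(we_3)=0$, there is no electric--magnetic term in i). The two other terms involve $(\partial_3^2+\omega^2)g$, which equals $-\Delta_{x'}g$ away from the origin. By the Fourier transform in $x'$, the pairing in i) is $(kl)^{-1}\mathfrak b(\psi_k,\psi_l)\,a\cdot a'$, where
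\[
\mathfrak b(\psi,\psi')=\int_{\R^2}\mathfrak m\,\hat\psi\,\overline{\hat\psi'}\,d\xi, \qquad
\mathfrak m(\xi)=|\xi|^2\int_\rho^{2\rho}\!\!\int_\rho^{2\rho}\operatorname{Re}\frac{e^{-(s+t)\sqrt{|\xi|^2-\omega^2}}}{2\sqrt{|\xi|^2-\omega^2}}\,ds\,dt.
\]
One has $\mathfrak m\ge\frac12\rho^2e^{-4\rho|\xi|}$ for $|\xi|>1$, and $\mathfrak m\ge-\rho^2$ for $|\xi|<1$.

Let $N=\lceil\sqrt k\rceil+N_0$, where $N_0$ is a large absolute constant. Inductively, choose $\psi_k$ in the span of the first $k+N^2$ Dirichlet eigenfunctions of the square, $\mathfrak b$-orthogonal to $\psi_1,\dots,\psi_{k-1}$, and orthogonal to the polynomials of degree less than $N$. Then $\|\nabla\psi_k\|\le CN$, and $|\hat\psi_k|\le C/N!$ for $|\xi|<1$. At least half of the mass of $|\hat\psi_k|^2$ thus lies in $\{1<|\xi|<CN\}$, and
\[
\mathfrak b(\psi_k,\psi_k)\ge\rho^2\big(\tfrac14e^{-C\rho N}-C/N!^2\big)\ge\tfrac18\rho^2e^{-C\rho N}.
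\]
As $k^{-2}\ge c\rho^4e^{-\rho\sqrt k}$, this proves i). If the square is small enough, a Helmholtz solution $w$ differs from its Taylor polynomial of degree $N-1$ by at most $Ce^{-4N}\|w\|_{L^2(\cZ)}$ on the support of $f_k^\pm$. This gives ii).
\end{proof}

A {\it channel} of radius $r\le1$ in a medium $A$ is the image of $r\cZ$ under an orientation preserving bi-Lipschitz map $\Phi$ with two properties. First, $\Phi$ is a rigid motion on each of the two ends $\{\pm x_3\ge\rho r/2\}$. Second, $A$ acts on the fields supported in the channel as the multiplication by
\[
\eps=\mu=\Phi_*I, \qquad \mbox{ where } \Phi_*\eps=\frac{D\Phi\,\eps\,D\Phi^T}{\det D\Phi}\circ\Phi^{-1}.
\]
The images of $\{\rho r\le\pm x_3\le2\rho r\}$ are the {\it terminals}. We apply Lemma~\ref{lem-channel} at the frequency $r\omega$, dilate unitarily, and transport by $\Phi$, treating fields as $1$-forms and sources as $2$-forms. This preserves the Maxwell equations and the pairing of sources with fields. We keep the notation $f_k^\pm,\tilde f_k^\pm$ for the transported sources.

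A {\it network} consists of the following data.
\begin{enumerate}
\item[a)] Finitely many disjoint open cubes, the {\it nodes}, which include the boundary cells; and finitely many disjoint channels in $\{d>3/10\}$, each having its terminals in two different nodes.
\item[b)] A partition of the indices $j$ of Lemma~\ref{lem-sensor}, which we call {\it signals}, into finitely many groups. Each unordered pair of groups, distinct or not, has its own node, called its {\it processor}, which is not a boundary cell.
\item[c)] For each signal $j$, a {\it route}. This is a tree of nodes and channels, rooted at the cell of $\varphi_j$, whose leaves are the processors of the pairs containing the group of $j$, and which contains no other processor.
\end{enumerate}
Let $L$ bound the depth of the routes, and suppose that the signals using any one channel come from at most $N$ cells.

\begin{lemma}\label{lem-net}
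Consider a network in a medium $A$, with $\rho L\sqrt N$ less than a small absolute constant, and let $b\in\{c_1,c_1/2\}$. Let $W$ be the union of the channels and $W'=W\cup\{d\le3/10\}$. Assume that $M\ge n$ bounds the number of nodes and channels, the bi-Lipschitz constants of the maps $\Phi$, $\|\sigma_0\|$, and $\|1_{W'}G_A1_{W'}\|_\theta$, and that
\[
u_A1_W=\cO(M)\sigma_bu_A.
\]
Let $T$ be a form which is $\cO(M^{-CL})$ in terms of $\sigma_bu_A$. Then $T_{A+X}=T_A+T$ for some $X=S^*YS$, where the rows of $S$ are those of $\sigma_{b/2}$ and some of the $f_k^\pm$, the symmetric operator $Y$ only couples rows in the same node, and $\|Y\|_\theta\le1/M$.
\end{lemma}

\begin{proof}
Let $y=M^{-C_0}$, where $C_0$ is a large absolute constant, and let $k_0$ be an integer to be chosen. In each channel, we give the signals $j$ which use it distinct mode numbers $k\in[k_0+q_j,k_0+2Nq_j]$. For each $j$, the operator $S$ has the {\it root} row $e^{-b\sqrt{q_j}/2}\varphi_j$, and it has the two rows $f_k^\pm$ in each channel of the route. Of these two, the one nearer to the root is an {\it output} and the other is an {\it input}. The roots also count as inputs. Each node of a route thus contains exactly one input of the signal.

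\medskip\noindent{\it Step 1: interaction of the rows.} Let $G_e$ be the operator $1_{r\cZ}G1_{r\cZ}$ transported to the channel $e$, and set $\cG=G_A-\sum_eG_e$. An electric or magnetic source $p=f_k^\pm-\tilde f_k^\pm$ is orthogonal to the Helmholtz solutions in $r\cZ$, so its field $Gp$ vanishes outside $r\cZ$. After transport, this field is a compactly supported solution in the medium $A$. Hence $\cG p=0$, and also $\la p,u_A\ra=0$. If $\tilde S$ is obtained from $S$ by replacing each $f_k^\pm$ by $\tilde f_k^\pm$, it follows that
\begin{equation}\label{gram}
Su_A=\tilde Su_A, \qquad SG_AS^*=\Gamma_s+\Gamma_0+\tilde S\cG\tilde S^*.
\end{equation}
Here $\Gamma_s+\Gamma_0=\sum_eSG_eS^*$. The part $\Gamma_s$ only couples rows in the same terminal, and the only entries of $\Gamma_0$ are the numbers $\tau_k$ between $f_k^+$ and $f_k^-$.

\medskip\noindent{\it Step 2: definition of $Y$.} Let $\alpha=C\rho L\sqrt N$. By assumption, $\alpha\le\min\{c_1/4,1/4\}$. Let $Y_0$ be the symmetric matrix which couples each input to the outputs of the same signal in the same node. Its entry is $ye^{(\alpha-b/2)\sqrt{q_j}}$ if the input is a root, and $y$ otherwise. For a row $i$ of the signal $j$, let $g_i$ be $e^{b\sqrt{q_j}/2}$ times the product of the entries of $Y_0$ and $\Gamma_0$ along the route from the root to $i$. By Lemma~\ref{lem-channel}, if $i$ is not a root, then
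\begin{equation}\label{gain}
g_*:=M^{-CL}e^{-\alpha\sqrt{k_0}}\le g_i\le e^{\alpha\sqrt{q_j}}.
\end{equation}
Our unknown is a symmetric operator $Z=(Z_{jj'})$ with $\|Z\|_\theta\le yg_*^2$. Let $Y_Z$ have the entry $Z_{jj'}/(g_ig_{i'})$ between the inputs $i,i'$ of $j,j'$ at the processor of their pair of groups, and no other entries. Set
\[
Y_1=Y_0+Y_Z, \qquad Y=Y_1(1+\Gamma_sY_1)^{-1}, \qquad \hat Y=Y_1(1-\Gamma_0Y_1)^{-1}.
\]
Then $Y$ only couples rows in the same node, and $\|Y\|_\theta\le CMy\le1/M$. By \eqref{res} and \eqref{gram},
\begin{equation}\label{net-1}
(T_{A+X}-T_A)(u,u')=\big\la\hat Y(1-\tilde S\cG\tilde S^*\hat Y)^{-1}\tilde Su_A,\tilde Su_A'\big\ra.
\end{equation}
In the expansion $\hat Y=\sum_l Y_1(\Gamma_0Y_1)^l$, a path can change its direction or its signal only at a processor. Hence, up to symmetry, the nonzero entries of $\hat Y$ are the following:
\begin{itemize}
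\item $g_{i'}/g_i$, between an input $i$ and an output $i'$ which follows it on the same route;
\item $Z_{jj'}/(g_ig_{i'})$, between inputs $i,i'$ on the paths of $j,j'$ to the processor of their pair of groups.
\end{itemize}

\noindent{\it Step 3: choice of $Z$.} Let $\lambda_i=g_i$ for a root and $\lambda_i=e^{-3\sqrt k}$ for a row $f_k^\pm$. Divide the $i$-th row of $\tilde S$ by $\lambda_i$ to obtain $\check S$, and set $\check Y_{ii'}=\lambda_i\hat Y_{ii'}\lambda_{i'}$. The root rows of $\check S$ form $\sigma_b$. By Lemma~\ref{lem-channel} ii) and the assumptions,
\[
\|\check S\cG\check S^*\|_\theta\le M^C, \qquad \check Su_A=K\sigma_bu_A, \qquad \|K\|_\theta\le M^C,
\]
where the root block of $K$ is the identity. By \eqref{gain}, summing over the rows which are not roots,
\[
\Big(\sum_i\lambda_i^2(g_i^2+g_i^{-2})\Big)^{1/2}\le M^{CL}e^{-\sqrt{k_0}}=:\beta.
\]
The root--root block of $\check Y$ is $Z$. When $\beta\le1$, the rest of $\check Y$ is an affine function of $Z$ whose value at $0$ and whose Lipschitz constant are at most $M^C\beta$. Since $\tilde S^*\hat Y\tilde S=\check S^*\check Y\check S$, the right-hand side of \eqref{net-1} equals $\la(Z+\mathcal F(Z))\sigma_bu_A,\sigma_bu'_A\ra$, where
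\[
\mathcal F(Z)=K^*\check Y(1-\check S\cG\check S^*\check Y)^{-1}K-Z.
\]
For some $M_1=M^C$ and for $\beta,t\le1/(4M_1)$, one has $\|\mathcal F(0)\|_\theta\le M_1\beta$, and $\mathcal F$ has Lipschitz constant at most $M_1(\beta+t)\le1/2$ on the ball $\|Z\|_\theta\le t$.

Take $t=yg_*^2/(4M_1)$. Since $2\alpha\le1/2$, we have $M_1\beta\le t/4$ once $\sqrt{k_0}$ is a large absolute multiple of $L\log M$. With this choice, $t\ge M^{-CL}$. For every symmetric $R$ with $\|R\|_\theta\le t/4$, the map $Z\mapsto R-\mathcal F(Z)$ is then a contraction of the ball into itself. Its fixed point gives the required $X$.
\end{proof}

\begin{remark}\label{rem-adm}\rm
The operator $X$ is a sum of terms $X_P$, one for each node. Suppose that $P$ has side $s$, that its terminals lie in $\{\delta_P>3/n\}$, and that $M\ge2/(s\eta)$. Then $X_P$ is admissible in $P$, even with $\eta/2$ in place of $\eta$, because $\|\cdot\|_{s\theta}\le s^{-1}\|\cdot\|_\theta$. The corresponding admissible family consists of the $\varphi_j$ in $P$.
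\end{remark}

\subsection{One step of the construction - Proof of Proposition~\ref{pro-step}}

Here $\Omega=Q$ and $h=1/n$. We first describe two networks and prove three lemmas. The proposition is proved afterwards.

\subsubsection{Some useful lemmas}

Let $Q'=\{d>3/2\}$. A {\it hub} is a boundary cell at distance at least $2h$ from the edges of $Q$. We join each boundary cell to a nearest hub by at most four steps through faces of boundary cells. To the interior of the inner face of each hub we attach two cubes with disjoint closures. The first, the {\it pillar}, has side $h/2$ and reaches $Q'$. The second has side $h/10$ and is the root of a binary tree of cubes: each cube of the tree carries two cubes, ten times smaller, on the face opposite to its base. The tree has depth $L_0=\lceil\log^2n\rceil$, so it has more leaves than there are hubs.

Where two cubes are adjacent, we use channels across the common face, near its center, for which $\Phi$ is a single rigid motion. Their radius is $1/20$ of the smaller side. Between two boundary cells we take two disjoint channels, one for each network.

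\smallskip
{\it Network I} has a single group, whose processor is $Q'$. Each signal travels to its hub, and then through the pillar to $Q'$.

{\it Network II} has one group for each hub, and each signal travels to its hub and then along the tree. The processor of a pair of equal groups is a leaf of the corresponding tree. For two different hubs, we reserve one leaf in each tree, join the two leaves by a channel, and take one of them as the processor.

\smallskip
The channels joining two leaves are defined as follows. Let $r$ be $1/20$ of the side of a leaf. Join the centers of the free faces of the paired leaves by disjoint smooth arcs of length at most $10$. We take the arcs in $\{1<d<7/5\}$, away from all the cubes, with straight normal segments of length $2r$ at both ends. Apart from these segments, they stay outside the cylinders of radius $r$ around the segments. For such an arc $\Gamma$, with a smooth normal frame $e_1,e_2$ which is constant on the segments, set
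\[
\Phi(x)=\Gamma(t)+\varsigma(t)\big(x_1e_1(t)+x_2e_2(t)\big) \quad \mbox{ for } |x'|<r,\ |x_3|\le\rho r/2.
\]
Here the arc length $t$ is an affine function of $x_3$. The function $\varsigma$ equals $1$ at both ends and decreases linearly, over a length $r$, to a small positive constant. We extend $\Phi$ by rigid motions, so that the two ends of $r\cZ$ go into the two leaves. The image of the middle part is a {\it rod}. If the constant is small enough, the rods are disjoint, $\Phi$ is bi-Lipschitz, and
\begin{equation}\label{rod}
|\partial_1\Phi|,\ |\partial_2\Phi|\le1, \qquad |\partial_3\Phi|\le C/(\rho r).
\end{equation}
Let $A_0$ be the regular medium equal to $\Phi_*I$ in the rods and to $I$ elsewhere.

In both networks $N\le C$. In the first $L\le6$, and in the second $L\le L_0+6$. Hence $\rho L\sqrt N$ is small. The terminals in any node $P\ne Q'$ lie in $\{\delta_P\ge c\rho\}\subset\{\delta_P>3/n\}$. They also lie in the first of the two sets
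\[
U=\{d<3/2-1/n\}, \qquad F'=\{d>3/2+1/n\},
\]
while the terminals in $Q'$ lie in the second.

\begin{lemma}\label{lem-rod}
Let $U_0$ be the complement of the rods in $Q$, and let $U_1=\{d<1/2\}\cup\{d>3\}$. If $\kappa\ge C_n$ and $\omega\le1/C_n$, then
\[
\|G_{A_0}\|_\theta\le C_n, \qquad \|1_{U_0}G_{A_0}1_{U_0}\|_\theta\le2, \qquad \|1_{U_1}(G_{A_0}-G)1_{U_1}\|_\theta\le n^{-m}.
\]
\end{lemma}

\begin{proof}
Since $\|G_{A_0}-G_{A_0}^0\|_\theta+\|G-G^0\|_\theta\le C_n/\kappa$, it suffices to treat the static operators. For an electric source $p$, the direct and the dual variational principles read
\[
\la G^0_{A_0}p,p\ra=\min_{w}\int_{\R^3}(\eps\nabla w\cdot\nabla w+2p\cdot\nabla w)=-\min_{\dive D=0}\int_{\R^3}\eps^{-1}(D-p)\cdot(D-p).
\]
Magnetic sources are treated in the same way. Taking $w=0$ and $D=0$, we get $\|1_{U_0}G^0_{A_0}1_{U_0}\|\le1$. For $p$ supported in $U_1$, we take $\nabla w=D-p=G^0p$, which is bounded by $n^C\|p\|$ on the rods. This gives
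\[
|\la(G^0_{A_0}-G^0)p,p\ra|\le n^C\|p\|^2\int_{\rm rods}\operatorname{tr}(\eps+\eps^{-1}).
\]
By \eqref{rod}, the integral over one rod is $\int(|D\Phi|^2+|\operatorname{cof}D\Phi|^2)\le Cr/\rho$. There are at most $Cn^4$ rods, and $r\le10^{-L_0}$ is smaller than any fixed power of $1/n$.
\end{proof}

\begin{lemma}\label{lem-J}
There is a linear map $J$ from free fields to sources supported in $\{3/10\le d\le1/3\}$ such that $Ju=\cO(n^C)\,u1_{\{d>1/5\}}$ and, whenever $A-I$ is supported in $\{d>1/3\}$,
\begin{equation}\label{J}
u_A=u+(G_A-G)Ju, \qquad T_A(u,u')=\la(G_A-G)Ju,Ju'\ra.
\end{equation}
\end{lemma}

\begin{proof}
On the cube $\{d>1/5\}$ there are bounded operators $\mathcal R,\mathcal P$ from $L^2$ to $H^1$ which are right inverses of the curl on divergence free fields and of the gradient on curl free fields, respectively; see \cite[Chapter I]{GR}. Let $\chi$ be a cutoff function equal to $0$ for $d\le3/10$ and to $1$ for $d\ge1/3$. Set
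\[
\tilde u=\Big(\nabla\big(\chi\mathcal P(E-\omega\mathcal RH)\big)+\omega\chi\mathcal RH,\ \nabla\big(\chi\mathcal P(H-\omega\mathcal RE)\big)+\omega\chi\mathcal RE\Big),
\]
\[
Ju=\omega^{-1}\M\tilde u-\tilde u=\big(\nabla\times(\chi\mathcal RE),\nabla\times(\chi\mathcal RH)\big)-\tilde u.
\]
The off-diagonal terms carry a factor $\omega\le\theta$, which gives the bound. Moreover $GJu=\tilde u$, and $\tilde u=u$ in $\{d>1/3\}$. This gives the support of $Ju$ and, since $G_A-G=G_AVG$, the identities \eqref{J}.
\end{proof}

We now come to the approximation of a nonlocal term by a regular medium.

\begin{lemma}\label{lem-approx}
There is an absolute constant $a_0$ with the following property. Given $n$ and $\epsilon>0$, for every sufficiently large $\kappa$ there exist $\omega_0>0$ and a finite set $\mathcal A$ of regular media, equal to $A_0$ in $U$ and in the pillars, such that the following holds. If $\omega\le\omega_0$ and $X$ is symmetric and supported in $F'$ with $\|X\|_\theta\le n^{-a_0}$, then some $A\in\mathcal A$ satisfies
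\[
\|1_U(G_A-G_{A_0+X})1_U\|_\theta\le\epsilon.
\]
\end{lemma}

\begin{proof}
Write $X=X^d+\theta X'$ and $G^s=G^0_{A_0+X^d}$. By \eqref{res},
\[
\|G_{A_0+X}-G^s-\theta G^sX'G^s\|_\theta\le C_n(\kappa^{-1}+\theta).
\]
The operator $1_{F'}G^0_{A_0}1_U$ is compact. Hence the pairs $(1_UG^s1_U,\,1_UG^sX'G^s1_U)$ form a precompact set in the operator norm, and this set does not depend on $\kappa$ or $\omega$. For a regular medium, $G_A=G_A^0+\omega G_A^1+O(\omega^2)$, where $G_A^1=(1+G_A^0V)G^1(1+VG_A^0)$ is off-diagonal. It is thus enough to fix $(X^d,X')$ and $\epsilon'>0$, and to find, for every large $\kappa$, a regular medium $A$ such that
\begin{equation}\label{goal}
\|1_U(G^0_A-G^s)1_U\|\le\epsilon', \qquad \|1_U(\kappa^{-1}G_A^1-G^sX'G^s)1_U\|\le\epsilon'.
\end{equation}
Fix a ball $\cB$ whose closure lies in the gap $\{3/2-1/n<d<3/2\}$ and avoids the pillars. We change $A_0$ only in $Q'$ and in $\cB$. Steps 1 and 2 are written for the permittivity, and they apply equally to the permeability.

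\medskip\noindent{\it Step 1: a maximum principle.} Let $X_1$ be the electric block of $X^d$. For $\phi\in H^{1/2}(\partial Q')$, set
\[
\cN(\phi)=\min\Big\{\int_{Q'}|\nabla w|^2+\la X_1\nabla w,\nabla w\ra : \ w=\phi \mbox{ on }\partial Q'\Big\}.
\]
We claim that the associated bilinear form satisfies $\cN(\phi^+,\phi^-)\le0$. Let $w^\pm$ be the harmonic extensions of the positive and negative parts $\phi^\pm$. By homogeneity we may assume that both equal $1$ at the center of $Q'$. By Harnack's inequality, $|\nabla w^\pm|\le n^C$ in $F'$. Therefore
\[
\cN(\phi^+,\phi^-)\le\int_{Q'}\nabla w^+\cdot\nabla w^-+2\|X_1\|\,\|\nabla w^+\|_{L^2(F')}\|\nabla w^-\|_{L^2(F')}\le\int_{Q'}\nabla w^+\cdot\nabla w^-+n^{C-a_0}.
\]
The function $z=\min\{w^+,w^-\}$ belongs to $H_0^1(Q')$, and $\nabla(w^+-z)\cdot\nabla(w^--z)=0$. The last integral thus equals $-\int|\nabla z|^2$. This is at most $-c$, since $z\ge c$ on a fixed ball. The claim follows if $a_0$ is large.

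\medskip\noindent{\it Step 2: the static part.} For a source $p$ supported in $U\cup\cB$, the number $\la G^sp,p\ra$ equals
\[
\cE_{\cN}(p)=\min_w\Big\{\int_{\R^3\setminus Q'}(\eps\nabla w\cdot\nabla w+2p\cdot\nabla w)+\cN(w|_{\partial Q'})\Big\}.
\]
For any nonnegative form $\cN$ which vanishes on constants, $\cE_\cN-\cE_0$ lies between $0$ and a fixed compact quadratic form. To see this, take the minimizer for $\cN=0$, make it constant near $\partial Q'$ by a cutoff, and use the Caccioppoli and Rellich theorems. Consequently, pointwise convergence of such forms $\cE_\cN$ implies convergence in norm. Note also that $\cE_\cN(p)$ passes to the limit along monotone sequences of continuous forms $\cN$.

For $\beta>0$, let
\[
\cN_\beta(\phi)=\min_\psi\big\{\cN(\psi)+\beta\|\phi-\psi\|^2_{L^2(\partial Q')}\big\}=\beta\la\phi-R_\beta\phi,\phi\ra, \qquad R_\beta=\beta(\beta+\cN)^{-1}.
\]
By Step 1, $R_\beta$ preserves positivity; this is the Beurling--Deny criterion, obtained by testing the equation with the negative part of the solution. Also $R_\beta1=1$. For a partition of $\partial Q'$ into dyadic squares $\Sigma_i$, we therefore have
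\[
\cN_\beta\Big(\sum_i t_i1_{\Sigma_i}\Big)=\sum_{i<j}c_{ij}(t_i-t_j)^2, \qquad c_{ij}=\beta\la R_\beta1_{\Sigma_i},1_{\Sigma_j}\ra\ge0.
\]
Take smaller concentric squares $\Sigma_i'$ and set
\[
\cN'(\phi)=\min_{(t_i)}\Big\{\beta\sum_i\int_{\Sigma_i'}(\phi-t_i)^2+\sum_{i<j}c_{ij}(t_i-t_j)^2\Big\}.
\]
If $\Sigma_i'$ increases to $\Sigma_i$ and the partition is then refined, $\cN'$ tends to $\cN_{\beta/2}$. This in turn tends to $\cN$ as $\beta\to\infty$. All three limits are monotone, so it suffices to approximate $\cE_{\cN'}$.

Inside $Q'$, erect disjoint prisms of a small height $t$ on the squares $\Sigma_i'$. Attach to their inner faces disjoint, connected, Lipschitz polyhedra $K_i$, arranged so that each pair $K_i,K_j$ is joined by its own cube of side $t$, through two opposite faces. This is possible in three dimensions. Give the prisms the conductivity $\beta t$, and the cubes the conductivity $c_{ij}/t$, in the direction of their axes only. Then add $kI$ in the sets $K_i$, and $k^{-1}I$ in all of $Q'$. The result is uniformly elliptic for each $k$.

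As $k\to\infty$, the corresponding minima tend to $\cE_{\cN'}(p)$. Indeed, a function of bounded energy is within $O(k^{-1/2})$ of a constant $t_i$ in $H^1(K_i)$. The Cauchy--Schwarz inequality along the axes then gives the lower bound. For the upper bound, take a Lipschitz competitor outside $Q'$. Give it the optimal values $t_i$ on the $K_i$, interpolate linearly along the axes, and extend it to a Lipschitz function in $Q'$.

We have thus found regular media whose static Green's operators converge to $G^s$ in norm on $U\cup\cB$.

\medskip\noindent{\it Step 3: the first order part.} Let $E$ and $H$ be the static fields given by $G^s$ for an electric source $p$ and a magnetic source $p'$, both supported in $U$. If $E=0$ in $\cB$, then $E=0$ in the whole gap by analyticity, and then $E=0$ in $Q'$ by coercivity. The same holds for $H$. Hence the compact bilinear form $(p,p')\mapsto\la X'(E,0),(0,H)\ra$ is a limit in norm of finite sums
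\begin{equation}\label{sum}
\sum_i t_i\,\big(E(x_i)\cdot e_i\big)\big(H(y_i)\cdot e_i'\big).
\end{equation}
Here $e_i,e_i'$ are unit vectors, and we may take the $x_i\in\cB$ distinct and the $y_i\in\cB$ distinct. Fix such a sum. Then fix a medium $(\eps,\mu)$ from Step 2 which satisfies the first inequality in \eqref{goal} and whose static fields change \eqref{sum} very little. From now on, $E$ and $H$ denote the fields of this medium. It remains to add approximately $\kappa$ times \eqref{sum} to $G_A^1$ without changing $1_UG_A^0 1_U$.

Let $D=\eps E+p$, and let $\mathbf a$ be the divergence free vector potential of $\mu H+p'$. Then $\la G_A^1(p,0),(0,p')\ra=\int(D-E)\cdot\mathbf a$. Replace $\eps$ by $\phi_*\eps$ and keep $\mu$, where the diffeomorphism $\phi$ is the identity outside a compact subset of $\cB$. The static fields do not change in $U$. The field $E$ changes by a compactly supported gradient, and $D$ is transported as a $2$-form. The first order form therefore changes by
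\begin{equation}\label{change}
\int_{\cB}(\phi_*D-D)\cdot\mathbf a, \qquad \mbox{ where } D=E \mbox{ and } \nabla\times\mathbf a=H \mbox{ in }\cB.
\end{equation}

Let $\varsigma>0$ be small. Near $y_i$ we use coordinates $(x',z)$ with origin $y_i$ and axis $e_i'$, and polar coordinates $(r,\vartheta)$ for $x'$. Choose rotations $O_i$ which map the third basis vector to $e_i$. By isotopy extension, there is a diffeomorphism $\psi$, compactly supported in $\cB$, such that
\[
\psi^{-1}(x',z)=x_i+O_i(e^{z/\varsigma}x',z) \quad \mbox{ for } r,|z|\le\varsigma \mbox{ and all } i.
\]
Fix a nonzero smooth function $\zeta\ge0$ with compact support in $(0,1)\times(-1,1)$, and let $\zeta_i=b_i\zeta(r/\varsigma,z/\varsigma)$ with $b_i \in \R$. Let $\phi_\kappa$ be the map $\vartheta\mapsto\vartheta+\kappa\zeta_i$ near each $y_i$, and the identity elsewhere. We take $\phi=\phi_\kappa\circ\psi$ and write $\tilde D=\psi_*D$. Then $\kappa^{-1}$ times \eqref{change} equals
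\[
\sum_i\int(\tilde D\cdot\nabla\zeta_i)\,(\mathbf a\cdot re_\vartheta)\circ\phi_\kappa+O(\kappa^{-1}).
\]
Expand $\mathbf a\cdot re_\vartheta$ in a Fourier series in $\vartheta$, and let $\bar a$ be its mean. The integrand vanishes where $\nabla\zeta_i=0$. By the Riemann--Lebesgue lemma, as $\kappa\to\infty$ the $i$-th term therefore tends to
\[
\int(\tilde D\cdot\nabla\zeta_i)\,\bar a=-\int\zeta_i\,\tilde D\cdot\nabla\bar a.
\]
The convergence is uniform for $\|p\|,\|p'\|\le1$, because the fields range over precompact sets of smooth functions.

By Stokes' theorem, $2\pi\bar a$ is the flux of $H$ through the disc of radius $r$ at height $z$. Hence $\nabla\bar a=(H(y_i)\cdot e_i')\,re_r+O(\varsigma^2)$. The flux of $\tilde D$ through the same disc is that of $E$ through a disc of radius $re^{z/\varsigma}$ near $x_i$. Since $\dive\tilde D=0$, differentiation in $z$ gives
\[
\int_0^{2\pi}\tilde D\cdot e_r\,r\,d\vartheta=-2\pi r^2\varsigma^{-1}e^{2z/\varsigma}\,E(x_i)\cdot e_i+O(\varsigma^2).
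\]
Finally, $\tilde D$ is bounded on the support of $\zeta_i$, uniformly in $\varsigma$. The limit is thus
\[
b_i\varsigma^4\Big(c_\zeta\big(E(x_i)\cdot e_i\big)\big(H(y_i)\cdot e_i'\big)+O(\varsigma)\Big), \qquad c_\zeta=2\pi\int\zeta\,r^3e^{2z}\,dr\,dz>0.
\]
We take $b_i=t_i/(c_\zeta\varsigma^4)$, then $\varsigma$ small, and then $\kappa$ large. This gives \eqref{goal}.
\end{proof}

\subsubsection{Proof of Proposition~\ref{pro-step}}

Let $X=S^*YS$ be as in Definition~\ref{def}, and let $(\varphi_j)$ be given by Lemma~\ref{lem-sensor}. By \eqref{S-bound}, $\|\sigma_0\|\le n^C$. We write $\sigma=\sigma_{c_1}$ and $\sigma'=\sigma_{c_1/2}$.

\medskip\noindent{\it Step 1: moving $X$ away from the boundary.} Let $F=\{d>3\}$, $X_F=1_FX1_F$, and $A_1=A_0+X_F$. By Lemma~\ref{lem-rod} and \eqref{res}, $\|1_{U_0}G_{A_1}1_{U_0}\|_\theta\le C$. From \eqref{master} and \eqref{J}, the three quantities
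\[
u1_{\{d>1/5\}}, \qquad Ju, \qquad (u_{A_1}-u)1_{U_0}
\]
are $\cO(n^C)\sigma u_{A_1}$. We decompose
\[
u1_{\{d\le3\}}=u1_{\{1/5\le d\le3\}}+u_{A_1}1_{\{d<1/5\}}-(u_{A_1}-u)1_{\{d<1/5\}}.
\]
Using \eqref{S-bound} for the first and the third term, and \eqref{master} for the second, we obtain
\[
S1_Fu=\cO(n^C)\sigma u_{A_1}, \qquad (S-S1_F)u=\cO(n^{C-m})\sigma u_{A_1}.
\]
Now $T_{I+X}(u,u')=\la Y(1-SGS^*Y)^{-1}Su,Su'\ra$, and $T_{I+X_F}$ is given by the same formula with $S1_F$ in place of $S$. Since $\|S-S1_F\|\le n^{2-m}$, their difference is $\cO(n^{C-m})$ in terms of $\sigma u_{A_1}$. The same is true of $T_{I+X_F}-T_{A_1}$, by \eqref{J}, \eqref{res}, and the last estimate of Lemma~\ref{lem-rod}.

We apply Lemma~\ref{lem-net} to Network I in the medium $A_1$, with $b=c_1$, $T=T_{I+X}-T_{A_1}$, and $M=n^{a_1}$. Here $a_1\ge a_0+7$ is a large absolute constant. As $L\le6$, the lemma applies once $m$ is a large enough multiple of $a_1$. {\it We fix $m$ in this way.} Let $X_{Q'}$ be the resulting term in the node $Q'$, and let $X_{\rm I}=S_{\rm I}^*Y_{\rm I}S_{\rm I}$ be the sum of the other terms. With $A_2=A_0+X_F+X_{Q'}$, we have
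\begin{equation}\label{step1}
T_{A_2+X_{\rm I}}=T_{I+X}.
\end{equation}
The rows of $S_{\rm I}$ are those of $\sigma'$ and functions supported in the terminals in $U\cap U_0$, and $\|Y_{\rm I}\|_\theta\le n^{-a_1}$.

\medskip\noindent{\it Step 2: approximation.} The operator $X_F+X_{Q'}$ is supported in $F'$, and $\|X_F+X_{Q'}\|_\theta\le n^{-a_0}$. For $\epsilon\in(0,1)$, Lemma~\ref{lem-approx} gives $A\in\mathcal A$ with $\|1_U(G_A-G_{A_2})1_U\|_\theta\le\epsilon$. In particular, the $\theta$-norm of $G_A$ is at most $C$ on $U\cap U_0$ and at most $C_n$ on $U$. By \eqref{master} and \eqref{J},
\[
Ju, \ S_{\rm I}u_A=\cO(n^C)\sigma'u_A, \qquad S_{\rm I}(u_{A_2}-u_A)=\cO(n^C\epsilon)\sigma'u_A.
\]
Set $A_3=A+X_{\rm I}$. From \eqref{res}, \eqref{J}, and \eqref{step1}, the form $T_{I+X}-T_{A_3}$ is $\cO(n^C\epsilon)$ in terms of $\sigma'u_A$. Moreover,
\[
u_{A_3}=u_A+G_AS_{\rm I}^*Y_{\rm I}(1-S_{\rm I}G_AS_{\rm I}^*Y_{\rm I})^{-1}S_{\rm I}u_A.
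\]
Hence $\sigma'u_{A_3}=(1+K)\sigma'u_A$ with $\|K\|_\theta\le n^{C-a_1}\le1/2$, because $a_1$ is large. Inverting $1+K$, we conclude that
\[
u_{A_3}1_{U\cap\{d>1/5\}}=\cO(C_n)\sigma'u_{A_3},
\]
and that $T_{I+X}-T_{A_3}$ is $\cO(n^C\epsilon)$ in terms of $\sigma'u_{A_3}$.

\medskip\noindent{\it Step 3: cancellation of the error.} The channels of Network II lie in $U$ and do not meet the support of $X_{\rm I}$, so they are channels in the medium $A_3$. By Step 2, the assumptions of Lemma~\ref{lem-net} on the network hold with $b=c_1/2$ and a constant $M=C_n$ which is {\it independent of $\epsilon$}. We take $M$ large enough for Remark~\ref{rem-adm} to apply in all the nodes. We then choose $\epsilon$ with $n^C\epsilon\le M^{-CL}$, then $\kappa$, and finally $\omega_0$. None of these choices depends on $X$.

Lemma~\ref{lem-net} gives $X_{\rm II}$ with $T_{A+X_{\rm I}+X_{\rm II}}=T_{I+X}$. By Remark~\ref{rem-adm}, $X_{\rm I}+X_{\rm II}$ is a sum of admissible operators in the boundary cells, the pillars, and the cubes of the trees. These cubes have total volume at most $9/n$, and $A=I$ in them. Since $\mathcal A$ is finite, its elements satisfy \eqref{ell} with a common $\Lambda\ge2$. \qed

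\subsection{Iteration - Proofs of Propositions~\ref{pro-cube} and \ref{pro-shell}}

We first note that a medium in a cube may be replaced by any other with the same response. Let $A=I+X+V$ be a medium in $\Omega$, where $X$ is supported in a cube $P$ and $V$ is supported outside $P$. Suppose that the media $I+X$ and $I+X'$ in $P$ have the same response. For a free field $u$ in $\Omega$, the field $w=u_A-GXu_A$ is free in $P$, and
\[
p=X'w_{I+X'}-Xw_{I+X}
\]
is orthogonal to all free fields in $P$. Testing with the fields of sources outside $\bar P$, we find that $Gp=0$ outside $\bar P$. Hence $u_A+Gp$ is the total field for $I+X'+V$. The response changes by $\la p,u'\ra=0$.

\subsubsection{Proof of Proposition~\ref{pro-cube}}

We apply Proposition~\ref{pro-step} in $Q$, then in each of the resulting cubes after a dilation, and so on. This is allowed, because the rescaled frequency only decreases. After $j$ steps, we have a medium $A^{(j)}=I+V_j$ with the response of $I+X$. Outside a union of cubes of volume at most $2^{-j}$, it is regular, satisfies \eqref{ell}, and is never changed again. In these cubes $V_j$ has norm at most $1/2$. Hence $V_j$ converges strongly to $V=A-I$, for a regular medium $A$ satisfying \eqref{ell}. After decreasing $\omega_0$, the operators $(1-GV_j)^{-1}$ are uniformly bounded. They therefore converge strongly to $(1-GV)^{-1}$, and $T_A=T_{I+X}$. \qed

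\subsubsection{Proof of Proposition~\ref{pro-shell}}

Take the cells of $\Omega_0$ as nodes, with a channel of radius $h/20$ at the center of each common face. Use one group, one interior cell as its processor, and shortest paths as routes. Now $L$ and $N$ are absolute constants, so $\rho L\sqrt N$ is small if $n$ was chosen large. Since $O\subset\{d>1/5\}$, it follows from \eqref{master} that the form $\la Tu,u'\ra$ is $\cO(n^C\|T\|/\theta)$ in terms of $\sigma_{c_1}u$. If $\|T\|$ is small enough, Lemma~\ref{lem-net} with $A=I$ and Remark~\ref{rem-adm} realize this form by admissible operators in the cells. We replace each of them by a regular medium, using Proposition~\ref{pro-cube}. \qed

\section{Proof of Theorem~\ref{thm}}\label{sc-thm}

We keep the real notation of Section~\ref{sc-real}. Theorem~\ref{thm} will follow from the next result by a change of variables.

\begin{proposition}\label{pro-cloak}
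Let $0<\omega\le\omega_0$. There exist $r_0>0$ and a regular medium $A$, equal to $I$ outside $[-3,3]^3$, with the following property. For every free field $u$ in $B_6$, the equation $\M u'=\omega Au'$ has a solution in $B_6$ which equals $u$ outside $[-3,3]^3$ and vanishes in $B_{r_0}$.
\end{proposition}

\begin{proof}
The medium has three layers. The outer one stops all but finitely many multipoles. The middle one is a resonator, and the inner one uses the resonant modes to cancel the remaining multipoles.

Let $\psi_l(t)=tj_l(t)$ and $\chi_l(t)=-ty_l(t)$ be the Riccati--Bessel functions, so that $\psi_l'\chi_l-\psi_l\chi_l'=1$. Let $\mathbf X$ run through a real orthonormal basis of the fields $x\times\nabla Y$ on the unit sphere, where $Y$ is a spherical harmonic of degree $l\ge1$. The regular TE modes are $E=\psi_l(\omega r)\mathbf X/r$, $H=\omega^{-1}\nabla\times E$, and the TM modes are obtained by exchanging $E$ and $H$. We denote all these modes by $R_\alpha$. The singular modes $N_\alpha$ are defined with $\omega\chi_l$ in place of $\psi_l$. For $p$ supported in $O$, the addition theorem (see, e.g., \cite[Chapter 2]{KH}) reads
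\begin{equation}\label{add}
Gp=\sum_\alpha\la p,R_\alpha\ra N_\alpha \ \mbox{ for } |x|>2, \qquad Gp=\sum_\alpha\la p,N_\alpha\ra R_\alpha \ \mbox{ for } |x|<1/2.
\end{equation}
The planes spanned by the pairs $R_\alpha,N_\alpha$ are mutually orthogonal in $[L^2(O)]^6$. Let $R_\alpha^*,N_\alpha^*$ be the dual basis of such a plane. By the asymptotics of Bessel functions, as $l\to\infty$ the product $\|R_\alpha\|\|N_\alpha\|$ grows like $4^l$ up to a power of $l$, whereas $\la R_\alpha,N_\alpha\ra$ grows at most like a power of $l$. Hence
\begin{equation}\label{dual}
\|R_\alpha^*\|\,\|N_\alpha^*\|\to0 \quad \mbox{ as } l\to\infty.
\end{equation}

We use Proposition~\ref{pro-shell} in the following way. If $A=I+V$ realizes $T$ and $u$ is free near $\bar\Omega_0$, then $Vu_A-Tu$ is orthogonal to the free fields in $\Omega_0$. Thus $u+GVu_A$ is a solution in the medium $A$ which equals $u+GTu$ outside $\bar\Omega_0$. By dilation, this statement, \eqref{add}, and \eqref{dual} have counterparts for smaller shells.

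\medskip\noindent{\it The middle layer.} Fix $l_1$ such that $2\|R_\alpha^*\|\|N_\alpha^*\|\le t(\omega)$ for $l\ge l_1$. We call the modes of degree $l<l_1$ {\it low}. Consider the layer $s<|x|<s+\tau$ with $\eps=(1+\lambda/(\omega\tau))I$ and $\mu=I$. The solution which equals $R_\alpha$ inside the layer has the form $a_\alpha R_\alpha+b_\alpha N_\alpha$ outside. As $\tau\to0$, the radial equations reduce to the jump conditions
\[
[f]=0,\ \ [f']=-\lambda\omega f \ \ \mbox{ (TE)}, \qquad [f]=\lambda\omega^{-1}f',\ \ [f']=0 \ \ \mbox{ (TM)}.
\]
Therefore, locally uniformly in $\lambda$,
\[
(a_\alpha,\omega b_\alpha)\to(1-\lambda\psi_l\chi_l,\ \lambda\psi_l^2) \ \ \mbox{ (TE)}, \qquad (a_\alpha,\omega b_\alpha)\to(1-\lambda\psi_l'\chi_l',\ \lambda\psi_l'^2) \ \ \mbox{ (TM)},
\]
where the functions are evaluated at $\omega s$. For a low mode, the limiting ratio $r_\alpha=b_\alpha/a_\alpha$ tends to $0$ if first $\lambda\to\infty$ and then $s\to0$. We fix $s<1/8$ such that, in the limit $\tau = 0$ and for all large $\lambda$,
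\begin{equation}\label{low}
a_\alpha\ne0 \quad \mbox{ and } \quad |r_\alpha|\,\|R_\alpha^*\|^2<t(\omega) \quad \mbox{ for all low } \alpha.
\end{equation}
For the TE modes of a large degree $l_0$, the limit of $a_\alpha$ changes sign at $\lambda=1/(\psi_{l_0}\chi_{l_0})\sim(2l_0+1)/(\omega s)$. For every large $l_0$, we can thus choose $0<\tau<s$ and $\lambda>0$ such that \eqref{low} holds and $a_\beta=0$ for all the TE modes $\beta$ of degree $l_0$. We require $l_0\ge l_1$, and that $2l_0+1$ exceed the number of low modes. We then assign to each low mode $\alpha$ its own TE mode $\beta=\beta(\alpha)$ of degree $l_0$.

\medskip\noindent{\it The inner layer.} Write $f\odot f'=f\otimes f'+f'\otimes f$. In the shell $\frac s{10}\Omega_0\subset B_s$, with the dual bases of $\frac s{10}O$, we realize
\[
T_{\rm in}=-\sum_{\alpha\ {\rm low}}\big(N^*_{\beta(\alpha)}+\zeta N_\alpha^*\big)\odot R^*_{\beta(\alpha)}.
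\]
By \eqref{dual}, its norm is at most $t(\omega s/10)$ if $l_0$ is large and then $\zeta>0$ is small. For $u=\zeta R_\alpha+R_{\beta(\alpha)}$, formula \eqref{add} shows that $u+GT_{\rm in}u$ equals $u$ outside this shell and vanishes in its cavity.

\medskip\noindent{\it The outer layer.} In $\Omega_0$ we realize
\[
T_{\rm out}=-\sum_{\alpha\ {\rm not\ low}}N_\alpha^*\odot R_\alpha^*-\sum_{\alpha\ {\rm low}}r_\alpha\,R_\alpha^*\otimes R_\alpha^*,
\]
whose norm is at most $t(\omega)$. We let $A=I$ outside the three layers, and we take $r_0=s/40$.

\medskip
By linearity there are two cases to consider. Suppose first that $u$ contains no low mode. By \eqref{add}, $u+GT_{\rm out}u$ equals $u$ outside $[-3,3]^3$ and vanishes in the cavity of $\Omega_0$, which contains the two other layers. This gives the required solution.

Suppose next that $u=R_\alpha$ is low. Start from the field $a_\alpha^{-1}(R_\alpha+\zeta^{-1}R_{\beta(\alpha)})$ between the inner and the middle layer. It extends inwards to a solution which vanishes in $B_{r_0}$. Since $a_{\beta(\alpha)}=0$, it extends outwards across the middle layer as
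\[
w=R_\alpha+r_\alpha N_\alpha+c_\alpha N_{\beta(\alpha)}
\]
for some constant $c_\alpha$. One has $T_{\rm out}w=-r_\alpha R_\alpha^*-c_\alpha R^*_{\beta(\alpha)}$. By \eqref{add}, $w+GT_{\rm out}w$ equals $w$ in the cavity of $\Omega_0$ and $R_\alpha$ outside $[-3,3]^3$. The solution thus extends across the outer layer as required.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm}.}
Choose $0<\varrho\le1/6$ with $\varrho\omega\le\omega_0$. Apply Proposition~\ref{pro-cloak} at the frequency $\varrho\omega$, and dilate the medium by the factor $\varrho$. We obtain a regular pair $(\eps,\mu)$, equal to $(I,I)$ outside $B_1$, which has the same property at the frequency $\omega$ with the cavity $B_{\varrho r_0}$. Let $F$ be a smooth radial diffeomorphism of $\R^3$ which maps $B_{\varrho r_0}$ onto $B_{3/2}$ and is the identity outside $B_{7/4}$. The pair
\[
(\eps_c,\mu_c)=(F_*\eps,F_*\mu)
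\]
is regular. By the invariance of the Maxwell equations, every free field in $B_2$, real or complex, agrees outside $B_{7/4}$ with a solution in this medium which vanishes in $B_{3/2}$. Applied to $(E,iH)$, this gives a solution as in i) which equals $(E,H)$ outside $B_2$.

To prove ii), subtract this solution from the given one. In the notation of Section~\ref{sc-real}, the difference $w$ is radiating and solves $\M w=\omega A_cw$ in $\R^3\setminus\bar B_1$, where $A_c=\operatorname{diag}(\eps_c,\mu_c)$. Let $U_\alpha$ be a solution which equals $R_\alpha$ outside $B_2$ and vanishes in $B_{3/2}$. Since $A_c$ is symmetric,
\[
\int_{B_3\setminus B_{5/4}}\big(\M w\cdot U_\alpha-w\cdot\M U_\alpha\big)\,dx=0.
\]
An integration by parts leaves only a term on $\partial B_3$. By the Wronskian relation, this term is a nonzero multiple of the $\alpha$-th coefficient in the expansion of $w$ in outgoing modes. All these coefficients therefore vanish, and $w=0$ outside $\bar B_2$. \qed

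\begin{thebibliography}{99}

\bibitem{AKLLY} H. Ammari, H. Kang, H. Lee, M. Lim, and S. Yu, {\it Enhancement of near cloaking for the full Maxwell equations}, SIAM J. Appl. Math. {\bf 73} (2013).

\bibitem{ALP} K. Astala, M. Lassas, and L. P\"aiv\"arinta, {\it The borderlines of invisibility and visibility in Calder\'on's inverse problem}, Anal. PDE {\bf 9} (2016).

\bibitem{BLZ} G. Bao, H. Liu, and J. Zou, {\it Nearly cloaking the full Maxwell equations: cloaking active contents with general conducting layers}, J. Math. Pures Appl. {\bf 101} (2014).

\bibitem{CS} M. Camar-Eddine and P. Seppecher, {\it Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. {\bf 12} (2002).

\bibitem{CZ} P. Caro and T. Zhou, {\it Global uniqueness for an IBVP for the time-harmonic Maxwell equations}, Anal. PDE {\bf 7} (2014).

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu, and L. Tao, {\it Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.

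\bibitem{Dem} M. N. Demchenko, {\it Nonunique continuation for the Maxwell system}, J. Math. Sci. {\bf 185} (2012).

\bibitem{GR} V. Girault and P.-A. Raviart, {\it Finite element methods for Navier--Stokes equations}, Springer, 1986.

\bibitem{GKLU1} A. Greenleaf, Y. Kurylev, M. Lassas, and G. Uhlmann, {\it Full-wave invisibility of active devices at all frequencies}, Comm. Math. Phys. {\bf 275} (2007).

\bibitem{GKLU2} A. Greenleaf, Y. Kurylev, M. Lassas, and G. Uhlmann, {\it Electromagnetic wormholes via handlebody constructions}, Comm. Math. Phys. {\bf 281} (2008).

\bibitem{GLU} A. Greenleaf, M. Lassas, and G. Uhlmann, {\it On nonuniqueness for Calder\'on's inverse problem}, Math. Res. Lett. {\bf 10} (2003).

\bibitem{KH} A. Kirsch and F. Hettlich, {\it The mathematical theory of time-harmonic Maxwell's equations}, Springer, 2015.

\bibitem{KOVW} R. V. Kohn, D. Onofrei, M. S. Vogelius, and M. I. Weinstein, {\it Cloaking via change of variables for the Helmholtz equation}, Comm. Pure Appl. Math. {\bf 63} (2010).

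\bibitem{KSVW} R. V. Kohn, H. Shen, M. S. Vogelius, and M. I. Weinstein, {\it Cloaking via change of variables in electric impedance tomography}, Inverse Problems {\bf 24} (2008).

\bibitem{Leo} U. Leonhardt, {\it Optical conformal mapping}, Science {\bf 312} (2006).

\bibitem{Mil} D. A. B. Miller, {\it On perfect cloaking}, Opt. Express {\bf 14} (2006).

\bibitem{MS} G. W. Milton and P. Seppecher, {\it Electromagnetic circuits}, Netw. Heterog. Media {\bf 5} (2010).

\bibitem{NT1} H.-M. Nguyen and L. Tran, {\it Approximate cloaking for electromagnetic waves via transformation optics: cloaking vs infinite energy}, arXiv:1811.00406.

\bibitem{NT2} H.-M. Nguyen and L. Tran, {\it Approximate cloaking for time-dependent Maxwell equations via transformation optics}, arXiv:1901.04330.

\bibitem{NV} H.-M. Nguyen and M. S. Vogelius, {\it Approximate cloaking for the full wave equation via change of variables}, SIAM J. Math. Anal. {\bf 44} (2012).

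\bibitem{NW} T. Nguyen and J.-N. Wang, {\it Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media}, Proc. Amer. Math. Soc. {\bf 140} (2012).

\bibitem{OPS} P. Ola, L. P\"aiv\"arinta, and E. Somersalo, {\it An inverse boundary value problem in electrodynamics}, Duke Math. J. {\bf 70} (1993).

\bibitem{OAI} OpenAI, {\it Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{PSS} J. B. Pendry, D. Schurig, and D. R. Smith, {\it Controlling electromagnetic fields}, Science {\bf 312} (2006).

\bibitem{Sharp} {\it Sharp nonuniqueness for Calder\'on's problem below $W^{1,2}$}, preprint, arXiv:2612.48640.

\end{thebibliography}

\end{document}
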